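\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\from}{\colon}
\newcommand{\res}{\upharpoonright}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
Suppose that $\Gamma$ is a countable non-abelian free group. We construct a free Borel
action of $\Gamma$, preserving an ergodic Borel probability measure $\mu$, whose orbit
equivalence relation $E$ has only the obvious homomorphisms. With respect to any Borel
probability measure, a Borel homomorphism from any subequivalence relation of $E$ to $E$
sends almost every point into its own $E$-class, except where its domain or target is
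hyperfinite. It follows that non-hyperfinite ergodic subequivalence relations of $E$ are
comparable under $\mu$-reducibility exactly when they are conjugate under the full group
of $E$, that every strictly increasing family of such relations of finite cost is an
antichain, and that their $\mathrm{II}_1$ factors embed into no non-integral amplification
of that of $E$.
\end{abstract}

\title[Actions with only inner homomorphisms]{Actions of free groups with only inner
homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Given equivalence relations $F$ and $E$ on sets $Y$ and $X$, a function $\phi \from Y \to X$
is a \emph{homomorphism} from $F$ to $E$ if $y \mathrel{F} y' \implies \phi(y) \mathrel{E}
\phi(y')$, and a \emph{reduction} if the converse holds as well. When $\nu$ is a Borel
probability measure on $Y$, we call $F$ \emph{$\nu$-reducible} to $E$ if some restriction of
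$F$ to a $\nu$-conull Borel set has a Borel reduction to $E$.

A Borel equivalence relation is \emph{hyperfinite} if it can be exhausted by an increasing
sequence of Borel equivalence relations with finite classes. It is \emph{$\nu$-hyperfinite}
if this is true of its restriction to some $\nu$-conull Borel set, and \emph{$\nu$-nowhere
hyperfinite} if it is false of its restriction to every $\nu$-positive Borel set. Our general
references are \cite{Kechris, KechrisMiller}.

Gaboriau--Popa \cite{GaboriauPopa} found continuum-many orbit-inequivalent free actions of
each countable non-abelian free group, and Hjorth \cite{Hjorth} strengthened inequivalence to
incomparability under reducibility. Conley--Miller \cite{ConleyMiller:Measure} isolated the
property behind these arguments, projective separability. In \cite{ConleyMiller:Actions},
they showed that if a projectively separable relation contains the orbits of one ergodic
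probability-measure-preserving free action of a non-abelian free group, then it contains an
increasing continuum of pairwise incomparable ones. The argument shows that only countably
many members of a suitable chain are reducible to any given member, and then thins out the
chain. It does not say which pairs of relations are comparable, nor what the reductions are.

Here we answer both questions for all of the non-hyperfinite subequivalence relations of a
suitable action, and in fact determine the homomorphisms between them.

\begin{introtheorem} \label{intro:main}
Suppose that $\Gamma$ is a countable non-abelian free group. Then there is a free Borel action
of $\Gamma$ on a Polish space $X$, with an ergodic invariant Borel probability measure $\mu$,
whose orbit equivalence relation $E$ has the following property. If $B \subseteq X$ is Borel,
$F$ is a Borel subequivalence relation of $E \res B$, $\phi \from B \to X$ is a Borel
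homomorphism from $F$ to $E$, and $\nu$ is a Borel probability measure on $B$ for which $F$ is
$\nu$-nowhere hyperfinite and $E$ is $(\phi_*\nu)$-nowhere hyperfinite, then
$\phi(x) \mathrel{E} x$ for $\nu$-almost all $x \in B$.
\end{introtheorem}

Neither hypothesis on $\nu$ can be omitted, since hyperfinite relations have outer
automorphisms and constant functions are homomorphisms. The second follows from the first
when $\phi$ is countable-to-one. Consequently, a nowhere hyperfinite countable Borel
equivalence relation has at most one countable-to-one Borel homomorphism to $E$, up to null
sets and motion within $E$-classes (see Theorem \ref{hom:unique}). Projective separability
asks only that the space of such homomorphisms be separable.

The \emph{full group} of $E$ consists of the Borel automorphisms of $X$ whose graphs are
contained in $E$. In the following statement, null sets are disregarded.

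\begin{introtheorem} \label{intro:classification}
Suppose that $E$ and $\mu$ are as in Theorem \ref{intro:main}, and that $F$ and $F'$ are
$\mu$-nowhere hyperfinite Borel subequivalence relations of $E$ with respect to which $\mu$ is
ergodic. Then $F$ is $\mu$-reducible to $F'$ if and only if an element of the full group of $E$
carries $F$ onto $F'$. If $F$ has finite cost and is properly contained in $F'$, then neither
relation is $\mu$-reducible to the other.
\end{introtheorem}

So within $E$, every strictly increasing family of relations generated by ergodic free actions
of finitely generated non-abelian free groups is already an antichain. There is also a
consequence for the associated von Neumann algebras.

\begin{introtheorem} \label{intro:factors}
Suppose that $E$ and $F$ are as in Theorem \ref{intro:classification}. If $L(F)$ embeds unitally
into the amplification $L(E)^t$, then $t$ is an integer. Moreover, every unital embedding of
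$L(E)$ into itself is an automorphism.
\end{introtheorem}

Free actions of free groups whose orbit equivalence relations have no outer automorphisms were
constructed by Popa--Vaes \cite{PopaVaes:Fundamental} and Gaboriau \cite{Gaboriau:Out}. Ioana
\cite{Ioana} classified translation actions on profinite groups with spectral gap up to orbit
equivalence and Borel reducibility. Popa--Vaes \cite{PopaVaes:Embeddings} determined the
embeddings between amplifications for other families of $\mathrm{II}_1$ factors. What is new in
Theorem \ref{intro:main} is that the subequivalence relation and the homomorphism are both
arbitrary. Its conclusion fails for translation actions, because of right translations. It also
fails for the action of $\mathrm{SL}_2(\Z)$ on the torus, the basic example of projective
separability, because translation by a rational point commutes with a subgroup of finite index.

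Our action is an inverse limit of random finite covers. Such towers were studied by
Ab\'ert--Elek \cite{AbertElek}, and the work closest to ours is that of Greb\'ik--Lutz
\cite{GrebikLutz}, who used them to construct a minimal non-measure-hyperfinite relation under
measure reducibility. They showed that the limit is hyperfinite with respect to every singular
measure, and report that such limits are almost surely orbit inequivalent \cite[Remark
4]{GrebikLutz}. We recover the former property for our towers, by a different argument, in
Proposition \ref{approx:continuity}.

The proof has two steps. The strong convergence theorem of Bordenave--Collins
\cite{BordenaveCollins} forces a homomorphism to be approximated by maps from each level of the
tower to that same level. This use of spectral gap is in the spirit of \cite{Ioana}. If the
homomorphism moved points out of their classes, then these maps would yield descriptions of the
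finite covers that are too short for random ones. The second step combines Gaboriau's technique
of recovering a transformation from its restriction to a small complete section
\cite{Gaboriau:Cost} with rewiring, as in \cite{Elek, AbertGelanderNikolov}, and with counting of
the sort used to bound sofic dimension by cost \cite{DykemaKerrPichot}.

In \S\ref{lifts}, we build the action. In \S\ref{approx}, we approximate homomorphisms on the
levels of the tower. In \S\ref{rewiring}, we carry out the rewiring. In \S\ref{hom}, we prove
Theorems \ref{intro:main} and \ref{intro:classification}, and in \S\ref{factors}, we prove Theorem
\ref{intro:factors}.

\section{Random lifts} \label{lifts}

Fix a set $S$ freely generating $\Gamma$, and finite sets $S_1 \subseteq S_2 \subseteq \cdots$ with
union $S$ and $|S_1| = 2$. Let $K_n$ denote the set of products of at most $n$ elements of
$S_n^{\pm 1}$.

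Suppose that $U$ is a finite $\Gamma$-set. A \emph{$\Gamma$-set over $U$} is a countable
$\Gamma$-set $Y$ together with an equivariant map $y \mapsto \bar{y}$ onto $U$. An example is
$\Gamma \times U$ with the diagonal action. Given $d \times d$ matrices $a_\gamma(u)$, for
$\gamma \in K_n$ and $u \in U$, we obtain an operator $a_Y$ on $\ell^2(Y; \C^d)$ by setting
\[
  (a_Y f)(y) = \sum_{\gamma \in K_n} a_\gamma(\bar{y}) f(\gamma \cdot y).
\]
Adjoints and products of such operators are given by coefficients which do not depend on $Y$. A
free orbit is determined, as a set over $U$, by the image of one of its points. So $\|a_Y\| =
\|a_{\Gamma \times U}\|$ whenever $\langle S_n \rangle$ acts freely on $Y$.

An \emph{$N$-lift} of $U$ is a $\Gamma$-set $V = U \times \{1, \dots, N\}$ over $U$ of the form
$s \cdot (u, j) = (s \cdot u, \sigma_{s,u}(j))$, where $\sigma_{s,u}$ is a permutation for all
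$s \in S$ and $u \in U$. We obtain a \emph{random} $N$-lift by choosing these permutations
independently and uniformly. Let $\ell^2_0(V; \C^d)$ denote the space of functions which sum to
zero on each fiber over $U$, and note that it is invariant under $a_V$. We say that $V$ is
\emph{$n$-good} if it has the following properties.
\begin{enumerate}
\item No element of $K_n \setminus \{1\}$ fixes more than $|V|/n$ points of $V$.
\item If $d \le |U|$ and $\|a_\gamma(u)\| \le n$ for all $\gamma \in K_n$ and $u \in U$, then
  \[ \|a_V \res \ell^2_0(V; \C^d)\| \le \|a_{\Gamma \times U}\| + 1/n. \]
\item If $l \le n$, and $H$ is a graph on $V$ of maximum degree at most $n$ in which $v$ and
  $s \cdot v$ are within distance $n$ for all $s \in S_l$ and $v \in V$, then $H$ has at least
  $(|S_l| - 1/n)|V|$ edges.
\end{enumerate}
These conditions become stronger as $n$ increases.

We use two facts about a uniformly random homomorphism $\sigma$ from a finitely generated free
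group $\Delta$ to the symmetric group on $N$ points. The first is that for each $w \in \Delta
\setminus \{1\}$, the proportion of points fixed by $\sigma(w)$ tends to zero in probability as
$N \to \infty$ \cite{Nica}. The second is that for each element of $M_r(\C) \otimes \C[\Delta]$, the
norm of its action on $\C^r$-valued functions of sum zero tends in probability to its norm in the
regular representation \cite[Theorem 3]{BordenaveCollins}. (As usual, the case $r = 1$ implies the
general case, since injective $*$-homomorphisms of $C^*$-algebras are completely isometric.)

\begin{proposition} \label{lifts:good}
Suppose that $U$ is a finite $\Gamma$-set and $n \ge 1$. Then the probability that a random
$N$-lift of $U$ is $n$-good tends to one as $N \to \infty$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the free group on $S_n \times U$, and let $w \from \langle S_n \rangle \times U \to
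\Delta$ be the cocycle for which $w(s, u)$ is the generator $(s, u)$. Then $\gamma \cdot (u, j) =
(\gamma \cdot u, \sigma(w(\gamma, u))(j))$. The homomorphism $(s, u) \mapsto s$ sends $w(\gamma, u)$
to $\gamma$, so $w(\gamma, u) \neq 1$ when $\gamma \neq 1$. The first fact therefore takes care of
condition (1).

The restriction of $a_V$ to $\ell^2_0(V; \C^d)$ is the action, on functions of sum zero, of an
element of $M_{d|U|}(\C) \otimes \C[\Delta]$ which does not depend on $N$. In the regular
representation, this element acts as $a_{U \times \Delta}$, where $\langle S_n \rangle$ acts on
$U \times \Delta$ through $w$. As this action is free, the second fact takes care of any single
instance of condition (2), even with $1/(2n)$ in place of $1/n$. The relevant coefficients form a
compact set, and both norms are Lipschitz functions of the coefficients, with a constant
independent of $N$. So finitely many such instances imply condition (2).

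For condition (3), fix $l \le n$ and set $k = |S_l|$ and $v = N|U|$. The number of graphs on $V$ with
at most $(k - 1/n)v$ edges is at most
\[
  \sum_{j \le (k - 1/n)v} v^{2j}/j! \le v^{(k - 1/n)v} e^v.
\]
If such a graph has maximum degree at most $n$, then its balls of radius $n$ have at most
$(n+1)^n$ points, so it satisfies the hypothesis of condition (3) for at most $(n+1)^{nkv}$ actions
of $\langle S_l \rangle$. Each of these occurs with probability at most $(N!)^{-k|U|} \le
(e/N)^{kv}$. The probability of failure is therefore at most $(cN^{-1/n})^v$, where $c$ does not
depend on $N$, and this tends to zero.
\end{proof}

For the rest of the paper, fix finite $\Gamma$-sets $X_n$ such that $X_0$ is a singleton and
$X_{n+1}$ is an $(n+10)$-good lift of $X_n$. Let $\mu$ be the measure on their inverse limit whose
marginals are uniform, let $X$ be the set of points of the inverse limit with trivial stabilizers,
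and let $E$ be the orbit equivalence relation on $X$. We write $x_n$ for the image of $x \in X$ in
$X_n$, and set $[u] = \{x \in X \mid x_n = u\}$ for $u \in X_n$.

\begin{proposition} \label{lifts:ergodic}
The space $X$ is Polish, and $\mu$ is an $E$-ergodic $E$-invariant probability measure on $X$.
\end{proposition}

\begin{proof}
The fixed points of each non-identity element of $\Gamma$ form a closed set, which is $\mu$-null by
condition (1). So $X$ is a $\mu$-conull $G_\delta$ set. Invariance is clear. By Kesten's formula,
the operator which averages over $S_1^{\pm 1}$ has norm $\sqrt{3}/2$ on a free $\Gamma$-set. By
condition (2), it has norm at most $\sqrt{3}/2 + 1/10 < 1$ on each of the spaces
$\ell^2_0(X_{n+1}; \C)$. As $L^2(\mu)$ is the orthogonal sum of these spaces and the constants,
every invariant function is constant.
\end{proof}

As $\Gamma$ is not amenable, $E$ is $\mu$-nowhere hyperfinite (see, for example, \cite[Proposition
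1.7]{JacksonKechrisLouveau}).

\section{Finite approximations} \label{approx}

We begin with a form of Kaimanovich's isoperimetric characterization of hyperfiniteness
\cite{Kaimanovich}. Given a graph $G$, we write $G_x$ for the set of neighbors of $x$. The
\emph{Radon--Nikodym cocycle} of an $F$-quasi-invariant measure $\nu$ is the Borel cocycle
$\rho \from F \to (0, \infty)$ such that $\nu(f(A)) = \int_A \rho(f(x), x) \, d\nu(x)$ for all Borel
injections $f$, defined on Borel sets $A$, whose graphs are contained in $F$ (see
\cite[\S8]{KechrisMiller}). If a Borel set is partitioned into finite subsets of $F$-classes in a
Borel fashion, then the conditional measure on each piece is proportional to $\rho(\cdot, z)$, for
any $z$ in the piece.

\begin{proposition} \label{approx:core}
Suppose that $B \subseteq X$ is Borel, $F$ is a Borel subequivalence relation of $E \res B$,
$\phi \from B \to X$ is a Borel homomorphism from $F$ to $E$, and $\nu$ is a Borel probability
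measure on $B$ for which $F$ is not $\nu$-hyperfinite. Then there exist $h > 0$, $l \ge 1$, a
$\nu$-positive Borel set $C \subseteq B$ for which $\nu \res C$ is $(F \res C)$-quasi-invariant, with
Radon--Nikodym cocycle $\rho$, and a Borel graph $G \subseteq F$ on $C$ such that:
\begin{enumerate}
\item[(a)] If $(x, y) \in G$, then $y \in K_l \cdot x$, $\phi(y) \in K_l \cdot \phi(x)$, and
  $\rho(x, y) \le l$.
\item[(b)] If $P$ is a finite subset of an $(F \res C)$-class and $z \in P$, then
  \[ \sum_{x \in P} |G_x \setminus P| \, \rho(x, z) \ge h \sum_{x \in P} \rho(x, z). \]
\end{enumerate}
If $\nu$ is a multiple of $\mu \res B$, then we can take $\rho = 1$.
\end{proposition}

\begin{proof}
Let $\nu'$ be a convex combination, with positive coefficients, of the translates of $\nu$ by
$\Gamma$. By restricting to the set where $d\nu/d\nu' > 0$, we can assume that $\nu$ is
$F$-quasi-invariant. For each $l$, consider the graph consisting of the pairs of distinct
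$F$-related points which satisfy the conclusion of condition (a) in both orders. The equivalence
relations generated by these graphs increase to $F$. By the Dye--Krieger theorem (see
\cite[Theorem 6.11]{KechrisMiller}), there is an $l$ for which the corresponding graph $G^*$
generates a relation which is not $\nu$-hyperfinite. We will show that some graph of the form
$G = G^* \res C$ is as desired.

Suppose not, and fix $h > 0$. We recursively define Borel sets $C_\alpha$, starting with $C_0 = B$
and taking intersections at limit stages. If $C_\alpha$ is $\nu$-positive, then so is the union of
the finite sets violating condition (b) for $G^* \res C_\alpha$, since we could otherwise remove its
saturation. By the proof of \cite[Lemma 7.3]{KechrisMiller}, these finite sets fall into countably
many Borel families, each consisting of pairwise disjoint and non-adjacent sets. Let $A_\alpha$ be
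the union of one such family, chosen to be $\nu$-positive, and let $N_\alpha$ be the set of
neighbors of $A_\alpha$ in $C_\alpha \setminus A_\alpha$. Then
\[
  \nu(N_\alpha) \le l \int_{A_\alpha} |G^*_x \cap (C_\alpha \setminus A_\alpha)| \, d\nu(x)
  \le lh\,\nu(A_\alpha).
\]
Set $C_{\alpha+1} = C_\alpha \setminus (A_\alpha \cup N_\alpha)$. At some countable stage, $C_\alpha$ is
$\nu$-null. The restriction of $G^*$ to $\bigcup_\alpha A_\alpha$ then has finite components, and this
set has measure at least $1 - lh$. By applying this with $h = 2^{-j}$ for each $j \in \N$ and
intersecting tails of the resulting sequence of sets, we see that $G^*$ generates a
$\nu$-hyperfinite relation, a contradiction.
\end{proof}

Measurability alone ensures that $\phi(x)_n$ is nearly determined by $x_m$, for some $m$ which can
be much larger than $n$. We next show that one can take $m = n$.

\begin{proposition} \label{approx:descent}
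Suppose that $B$, $F$, $\phi$, and $\nu$ are as in Proposition \ref{approx:core}. Then there exist a
$\nu$-positive Borel set $C \subseteq B$ and functions $\psi_n \from X_n \to X_n$ such that
$\nu \res C \ll \mu$ and
\[
  \nu(\{x \in C \mid \phi(x)_n \neq \psi_n(x_n)\}) \to 0.
\]
\end{proposition}

\begin{proof}
Fix $C$, $G$, $h$, and $l$ as in Proposition \ref{approx:core}, with $h \le 1$. By restricting and
normalizing, we can assume that $B = C$. Let $(\gamma_i, \delta_i)_{i \in I}$ enumerate
$K_l \times K_l$, and set
\[
  D_i = \{x \in C \mid (x, \gamma_i \cdot x) \in G \text{ and } \phi(\gamma_i \cdot x) =
  \delta_i \cdot \phi(x)\}.
\]
By condition (a), every pair in $G$ is of the form $(x, \gamma_i \cdot x)$ with $x \in D_i$, and the
density $r_i$ of $(\gamma_i)_*(\nu \res D_i)$ with respect to $\nu$ is at most $l$. Equip
$\Gamma \times X$ with the diagonal action, and with the product $\tilde{\nu}$ of counting measure
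and $\nu$. Set $c = h^2/(4|I|)$.

\begin{lemma} \label{approx:gap}
If $K \subseteq \Gamma$ is finite and $f \from \Gamma \times C \to [0, \infty)$ is a bounded Borel
function supported on $K \times C$, then
\[
  \sum_{i \in I} \int_{\Gamma \times D_i} |f(\gamma_i \cdot z) - f(z)|^2 \, d\tilde{\nu}(z)
  \ge c \int f^2 \, d\tilde{\nu}.
\]
\end{lemma}

\begin{proof}
Lift $G$ to $\Gamma \times C$ by joining $z$ to $\gamma_i \cdot z$ whenever $z \in \Gamma \times D_i$.
The function $(\gamma, x) \mapsto \gamma^{-1} \cdot x$ is constant on the components of this graph.
So if $A \subseteq K \times C$ is Borel, then the components of the restriction of the graph to $A$
are finite, and project injectively to $C$. By applying condition (b) to their projections and
integrating, we obtain
\[
  \sum_{i \in I} \tilde{\nu}(\{z \in A \cap (\Gamma \times D_i) \mid \gamma_i \cdot z \notin A\})
  \ge h\,\tilde{\nu}(A).
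\]
Now take $A = \{z \mid f(z)^2 > t\}$ and integrate over $t > 0$. As $a^2 - b^2 \le 2a|a - b|$ for
$a, b \ge 0$, it follows that
\[
  h \int f^2 \, d\tilde{\nu} \le 2 \sum_{i \in I} \int_{\Gamma \times D_i}
  f(z)\,|f(\gamma_i \cdot z) - f(z)| \, d\tilde{\nu}(z),
\]
and the Cauchy--Schwarz inequality yields the lemma.
\end{proof}

Fix $n$, and let $\Gamma$ act on $\mathcal{H} = \ell^2(X_n)$ by $(\delta\xi)(\delta \cdot v) = \xi(v)$.
For $u \in X_n$, define $\alpha_i(u), \beta_i(u) \ge 0$ by
\[
  \alpha_i(u)^2 = \frac{\nu(D_i \cap [u])}{\nu([\gamma_i \cdot u])}
  \quad \text{and} \quad
  \beta_i(u)^2 = \frac{\nu(D_i \cap [u])}{\nu([u])},
\]
where $0/0 = 0$. These are the averages of $r_i$ over $[\gamma_i \cdot u]$ and of $1_{D_i}$ over
$[u]$, so $\alpha_i \le \sqrt{l}$ and $\beta_i \le 1$. For each $\Gamma$-set $Y$ over $X_n$, define
operators on $\ell^2(Y; \mathcal{H})$ by
\[
  (T_i f)(y) = \alpha_i(\bar{y}) f(\gamma_i \cdot y) - \beta_i(\bar{y}) \, \delta_i f(y)
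  \quad \text{and} \quad
  L_Y = Z + \sum_{i \in I} T_i^* T_i,
\]
where $Z$ is multiplication by the characteristic function of $\{y \mid \nu([\bar{y}]) = 0\}$. Then
$0 \le L_Y \le c'$, where $c' = 1 + |I|(1 + \sqrt{l})^2$.

\begin{lemma} \label{approx:finitegap}
If $m \ge n \ge \max(l, c', 2/c)$, $f \in \ell^2(X_m; \mathcal{H})$, and $f'$ is obtained by averaging
$f$ over the fibers of $X_m \to X_n$, then $\langle L_{X_m} f, f \rangle \ge (c/2) \|f - f'\|^2$.
\end{lemma}

\begin{proof}
We first show that $L_{\Gamma \times X_n} \ge c$. Given a finitely supported $g \from \Gamma \times X_n
\to \mathcal{H}$, apply Lemma \ref{approx:gap} to the function $(\gamma, x) \mapsto
\|g(\gamma, x_n)\| / \nu([x_n])^{1/2}$, taken to be zero where the denominator vanishes. The
right-hand side is $c\|g - Zg\|^2$, while the left-hand side is
\[
  \sum_{i \in I} \sum_{y \in \Gamma \times X_n}
  \bigl( \alpha_i(\bar{y}) \|g(\gamma_i \cdot y)\| - \beta_i(\bar{y}) \|g(y)\| \bigr)^2
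  \le \sum_{i \in I} \|T_i g\|^2.
\]
As $c \le 1$, the claim follows.

The operator $c' - L_Y$ is of the form $a_Y$, with coefficients supported on $K_l$, and
$\|a_{\Gamma \times X_n}\| \le c' - c$. The coefficients are blocks of $a_{\Gamma \times X_n}$, so they
have norm at most $c'$. For each $j \ge n$, we can view them as functions on $X_j$ and apply
condition (2) to the lift $X_{j+1}$ of $X_j$. It follows that $L_{X_{j+1}} \ge c/2$ on
$\ell^2_0(X_{j+1}; \mathcal{H})$. Now $\ell^2(X_m; \mathcal{H})$ is the orthogonal sum of the pullbacks
of $\ell^2(X_n; \mathcal{H})$ and of $\ell^2_0(X_{j+1}; \mathcal{H})$, for $n \le j < m$. Pulling back is a
multiple of an isometry and intertwines our operators. So each summand is invariant under
$L_{X_m}$, which is non-negative on the first and at least $c/2$ on the others.
\end{proof}

Suppose now that $m \ge n \ge \max(l, c', 2/c)$. Let $\lambda$ be the push-forward of $\nu$ to
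$X \times X_n$ through $x \mapsto (x, \phi(x)_n)$, and let $\lambda_m$ be its marginal on
$X_m \times X_n$. Define a unit vector $f \in \ell^2(X_m; \mathcal{H})$ by $f(y)(v) =
\lambda_m(y, v)^{1/2}$. Then $Zf = 0$, and as $(a - b)^2 \le |a^2 - b^2|$ for $a, b \ge 0$, we have
\[
  \|T_i f\|^2 \le \sum_{y, v} \bigl| \alpha_i(\bar{y})^2 \lambda_m(\gamma_i \cdot y, \delta_i \cdot v)
  - \beta_i(\bar{y})^2 \lambda_m(y, v) \bigr|.
\]
The definition of $D_i$ ensures that
\[
  \int_{[\gamma_i \cdot y] \cap \phi^{-1}([\delta_i \cdot v])} r_i \, d\nu
  = \int_{[y] \cap \phi^{-1}([v])} 1_{D_i} \, d\nu.
\]
Let $\mathbb{E}_n$ denote conditional expectation given $x_n$, with respect to $\nu$. The two terms
within the absolute value are obtained from these two integrals by applying $\mathbb{E}_n$ to the
integrands. Hence
\[
  \|T_i f\|^2 \le \|r_i - \mathbb{E}_n r_i\|_{L^1(\nu)} + \|1_{D_i} - \mathbb{E}_n 1_{D_i}\|_{L^1(\nu)}.
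\]
Martingale convergence and Lemma \ref{approx:finitegap} therefore yield $\epsilon_n \to 0$, not
depending on $m$, for which $\|f - f'\| \le \epsilon_n$.

By the Cauchy--Schwarz inequality, $\lambda_m$ is within $\ell^1$-distance $2\epsilon_n$ of the
function $(y, v) \mapsto f'(y)(v)^2$, which depends only on $(\bar{y}, v)$. So it is within
$\ell^1$-distance $4\epsilon_n$ of its own average over the fibers of $X_m \to X_n$. This average is
the marginal on $X_m \times X_n$ of the measure $\lambda'$ given by
\[
  \lambda'(A \times \{v\}) = \sum_{u \in X_n} \lambda_n(u, v) \, \mu_u(A),
\]
where $\mu_u$ is the normalized restriction of $\mu$ to $[u]$. As $m$ was arbitrary, it follows that
$|\lambda(R) - \lambda'(R)| \le 4\epsilon_n$ for all Borel sets $R \subseteq X \times X_n$.

If $A$ is $\mu$-null, then taking $R = A \times X_n$ shows that $\nu(A) \le 4\epsilon_n$ for all
sufficiently large $n$. Thus $\nu \ll \mu$. Taking $R = \{(x, \phi(x)_n) \mid x \in C\}$ shows that
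\[
  \sum_{u, v \in X_n} \lambda_n(u, v) \bigl( 1 - \mu_u(\phi^{-1}([v])) \bigr) \le 4\epsilon_n.
\]
Let $\psi_n(u)$ be a value of $v$ maximizing $\mu_u(\phi^{-1}([v]))$. This quantity is at most $1/2$
for all other $v$, so $\nu(\{x \in C \mid \phi(x)_n \neq \psi_n(x_n)\}) \le 8\epsilon_n$.
\end{proof}

As a special case, we obtain the analog for our tower of the main result of \cite{GrebikLutz}.

\begin{proposition} \label{approx:continuity}
Suppose that $\nu$ is a Borel probability measure on $X$ for which $E$ is $\nu$-nowhere hyperfinite.
Then $\nu \ll \mu$.
\end{proposition}

\begin{proof}
If $B$ is $\mu$-null and $\nu$-positive, then we obtain a contradiction by applying Proposition
\ref{approx:descent} to $E \res B$, the identity, and the normalized restriction of $\nu$ to $B$.
\end{proof}

We say that a Borel function $\phi$ from a Borel set $C \subseteq X$ to $X$ is \emph{level
preserving} if $\phi_*(\mu \res C) \ll \mu$ and there are functions $\psi_n \from X_n \to X_n$ for
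which $\mu(\{x \in C \mid \phi(x)_n \neq \psi_n(x_n)\}) \to 0$. At most $|X_n|/k$ points have more
than $k$ preimages under $\psi_n$, so absolute continuity then ensures that
\begin{equation} \label{approx:fibers}
  \lim_{k \to \infty} \sup_{n \in \N} \mu(\{x \in C \mid |\psi_n^{-1}(\phi(x)_n)| > k\}) = 0.
  \tag{$*$}
\end{equation}

\begin{proposition} \label{approx:injective}
Suppose that $C \subseteq X$ is a $\mu$-positive Borel set and $\phi \from C \to X$ is level
preserving. Then $\phi$ has an injective restriction to a $\mu$-positive Borel set, under which both
images and preimages of $\mu$-null sets are $\mu$-null.
\end{proposition}

\begin{proof}
By the Borel--Cantelli lemma, there is an infinite set $J \subseteq \N$ such that, after discarding a
null set, each $x \in C$ satisfies $\phi(x)_n = \psi_n(x_n)$ for all but finitely many $n \in J$. By
\eqref{approx:fibers}, there exists $k$ for which the set
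\[
  C' = \{x \in C \mid |\psi_n^{-1}(\phi(x)_n)| \le k \text{ for infinitely many } n \in J\}
\]
is $\mu$-positive. Any $k + 1$ distinct points have distinct images in $X_n$ for all sufficiently
large $n$, so $\phi$ is at most $k$-to-one on $C'$. By the Lusin--Novikov theorem \cite[Theorem
18.10]{Kechris}, it is injective on a $\mu$-positive Borel set $C'' \subseteq C'$. It only remains to
discard the null set of points of $C''$ at whose images the density of $\phi_*(\mu \res C'')$
vanishes.
\end{proof}

\section{Rewiring} \label{rewiring}

For $l \ge 1$, let $T_l$ denote the forest on $X$ which has an edge joining $x$ to $s \cdot x$ for
each $(s, x) \in S_l \times X$. We identify its set of edges with $S_l \times X$, and equip it with the
product $\mu_l$ of counting measure and $\mu$. We next show that if an injective homomorphism moves
every point out of its class, then an arbitrarily small part of it can replace a fixed set of edges
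of positive measure.

\begin{proposition} \label{rewiring:cost}
Suppose that $B \subseteq X$ is Borel, $F$ is a Borel subequivalence relation of $E \res B$ which is
not $(\mu \res B)$-hyperfinite, and $\phi \from B \to X$ is an injective Borel homomorphism from $F$
to $E$ such that no $x \in B$ is $E$-related to $\phi(x)$. Then there exist $l \ge 1$ and Borel sets
$A \subseteq B$ and $D \subseteq T_l$, with $\mu(A) < \mu_l(D)$, such that the endpoints of each edge in
$D$ are connected in the graph
\[
  H = (T_l \setminus D) \cup \{\{x, \phi(x)\} \mid x \in A\}.
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{approx:core} to the normalized restriction of $\mu$ to $B$, obtaining $C$,
$G$, $h$, and $l$. At least $h|P|$ edges of $G$ then leave each finite subset $P$ of a
$G$-component. In particular, every $G$-component is infinite.

Let $[x, y]$ denote the set of edges on the $T_l$-path from $x$ to $y$. For each edge $e$ of $T_l$,
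let $G(e)$ be the set of edges $\{x, y\}$ of $G$ for which $e \in [x, y] \cup [\phi(x), \phi(y)]$. As
both paths have length at most $l$ and $\phi$ is injective, there is a finite bound $M$ on the
cardinalities of the sets $G(e)$. We say that $e$ is \emph{splitting} if there are points $x$ and $y$
of the same $G$-component, both lying in infinite components of $G \setminus G(e)$, for which
$e \in [x, y]$.

\begin{lemma}
The set of splitting edges is $\mu_l$-positive.
\end{lemma}

\begin{proof}
As $C$ is $\mu$-positive and $\mu$ is invariant, it is sufficient to show that for each $G$-component
$Q$, the $T_l$-component containing $Q$ has a splitting edge. By K\"onig's lemma, this tree contains a
ray, each of whose edges has infinitely many points of $Q$ on its far side. The near sides of these
edges exhaust the tree. So there is an edge $e$ of the ray for which the set $P$ of points of $Q$ on
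the near side has more than $M/h$ elements. Every edge of $G$ leaving $P$ is in $G(e)$, so $P$ is
infinite. The removal of $G(e)$ cuts $Q$ into finitely many components, each contained in $P$ or in
$Q \setminus P$. Both of these sets therefore contain infinite components, so $e$ is splitting.
\end{proof}

Use the Lusin--Novikov theorem to choose witnesses $x_e$ and $y_e$ for each splitting edge $e$ in a
Borel fashion. As $\phi(x_e)$ is not $E$-related to $x_e$, we have
$e \notin [\phi(x_e), \phi(y_e)]$. Fix an integer $R > M/h$, and let $N(e)$ be the finite set of edges
$e' \neq e$ of $T_l$ such that at least one of the following holds.
\begin{itemize}
\item The edge $e'$ is in $[x_e, y_e] \cup [\phi(x_e), \phi(y_e)]$.
\item An endpoint of an edge in $G(e')$ is within $G$-distance $2R$ of $x_e$, of $y_e$, or of an
  endpoint of an edge in $G(e)$.
\end{itemize}
Assign to each splitting edge $e$ the first set, in a countable basis for $S_l \times X$, which
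contains $e$ and is disjoint from $N(e)$. Some basic set is assigned to a $\mu_l$-positive Borel set
$D$ of splitting edges, and then $D \cap N(e) = \emptyset$ for all $e \in D$. Set
$G' = G \setminus \bigcup_{e \in D} G(e)$.

\begin{lemma} \label{rewiring:infinite}
If $e \in D$, then the $G'$-components of $x_e$ and $y_e$ are infinite.
\end{lemma}

\begin{proof}
By symmetry, it is enough to rule out the possibility that the $G'$-component $P$ of $x_e$ is finite.
Let $D_P$ be the set of $e' \in D$ for which $G(e')$ contains an edge leaving $P$, and for each such
$e'$, fix an endpoint $z_{e'} \in P$ of such an edge. Then $h|P| \le M|D_P|$, so $|P| < R|D_P|$.

The $G$-balls of radius $R$ around the points $z_{e'}$ are pairwise disjoint. If there are at least
two of them, then the connectedness of $P$ ensures that each contains at least $R$ points of $P$,
which is impossible. So $D_P$ consists of a single edge $e'$, and $|P| < R$. Then $z_{e'}$ is within
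$G$-distance $R$ of $x_e$, so $e' = e$. But then the component of $x_e$ in $G \setminus G(e)$ is
contained in $P$, contradicting the choice of $x_e$.
\end{proof}

By the marker lemma \cite[Lemma 6.7]{KechrisMiller}, there is a Borel set $A \subseteq C$, with
$\mu(A) < \mu_l(D)$, which meets every infinite $G'$-component. If $\{x, y\}$ is an edge of $G'$, then
both $[x, y]$ and $[\phi(x), \phi(y)]$ avoid $D$. It follows that if $x$ is $G'$-connected to a point
$x' \in A$, then $H$ connects $x$ to $x'$, $x'$ to $\phi(x')$, and $\phi(x')$ to $\phi(x)$.

Suppose now that $e \in D$. By Lemma \ref{rewiring:infinite}, $H$ connects $x_e$ to $\phi(x_e)$ and
$y_e$ to $\phi(y_e)$. It connects $\phi(x_e)$ to $\phi(y_e)$, since the path between them avoids $D$.
So it connects $x_e$ to $y_e$. As $e$ is the only edge of $[x_e, y_e]$ in $D$, it also connects the
endpoints of $e$.
\end{proof}

For level-preserving homomorphisms, this saving passes to the finite covers.

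\begin{proposition} \label{rewiring:finite}
Suppose that $B$, $F$, and $\phi$ are as in Proposition \ref{rewiring:cost}, and that images and
preimages of $\mu$-null sets under $\phi$ are $\mu$-null. Then $\phi$ is not level preserving.
\end{proposition}

\begin{proof}
Suppose, towards a contradiction, that there are functions $\psi_n$ witnessing that it is. Fix $A$,
$D$, $H$, and $l$ as in Proposition \ref{rewiring:cost}, as well as sets $A_n \subseteq X_n$ and
$D_n \subseteq S_l \times X_n$ whose preimages converge in measure to $A$ and $D$. Let $H_n$ be the
graph on $X_n$ which joins $u$ to $s \cdot u$ whenever $(s, u) \in (S_l \times X_n) \setminus D_n$, and
joins $u$ to $\psi_n(u)$ whenever $u \in A_n$ and $|\psi_n^{-1}(\psi_n(u))| \le n/2$, loops being
omitted.

We say that $x \in X$ is \emph{$n$-bad} if there is an edge of $H$, either of the form $(s, x)$ or of
the form $\{x, \phi(x)\}$ with $x \in A$, whose endpoints project to points of $X_n$ which are neither
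equal nor $H_n$-adjacent. Our choice of $A_n$, $D_n$, and $\psi_n$, together with
\eqref{approx:fibers}, ensures that the measure of the set of $n$-bad points tends to zero. So there
is an infinite set $J \subseteq \N$ for which the set of points that are $n$-bad for infinitely many
$n \in J$ is $\mu$-null. Its saturation under $E$, $\phi$, and $\phi^{-1}$ is then $\mu$-null as well.

It follows that for $\mu_l$-almost every $e \in D$ and all sufficiently large $n \in J$, a fixed
$H$-path between the endpoints of $e$ projects to an $H_n$-walk of length at most $n$. So if $D_n'$
is the set of $(s, u) \in D_n$ for which $u$ and $s \cdot u$ are not within $H_n$-distance $n$, then
$|D_n'|/|X_n| \to 0$ along $J$. Let $H_n'$ be obtained from $H_n$ by joining $u$ to $s \cdot u$ for all
$(s, u) \in D_n'$. Its maximum degree is at most $2|S_l| + 1 + n/2$, so it satisfies the hypothesis of
condition (3) for all sufficiently large $n$. But along $J$, it has at most
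\[
  \bigl( |S_l| - \mu_l(D) + \mu(A) + o(1) \bigr) |X_n|
\]
edges. As $\mu(A) < \mu_l(D)$, this contradicts the fact that $X_n$ is an $n$-good lift of $X_{n-1}$.
\end{proof}

\section{Homomorphisms and antichains} \label{hom}

Along with Proposition \ref{lifts:ergodic}, the following yields Theorem \ref{intro:main}.

\begin{theorem} \label{hom:main}
Suppose that $B \subseteq X$ is Borel, $F$ is a Borel subequivalence relation of $E \res B$,
$\phi \from B \to X$ is a Borel homomorphism from $F$ to $E$, and $\nu$ is a Borel probability measure
on $B$ for which $F$ is $\nu$-nowhere hyperfinite and $E$ is $(\phi_*\nu)$-nowhere hyperfinite. Then
$\phi(x) \mathrel{E} x$ for $\nu$-almost all $x \in B$.
\end{theorem}

\begin{proof}
Suppose not. The hypotheses pass to $\nu$-positive Borel subsets of $B$, so we can assume that no
$x \in B$ is $E$-related to $\phi(x)$. Fix $C$ as in Proposition \ref{approx:descent}. By discarding a
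$\nu$-null set, we can assume that $\mu \res C$ and $\nu \res C$ are equivalent. Proposition
\ref{approx:continuity} ensures that $\phi_*\nu \ll \mu$, so $\phi \res C$ is level preserving. Let
$C' \subseteq C$ be the set given by Proposition \ref{approx:injective}. Then $F \res C'$ is not
$(\mu \res C')$-hyperfinite and $\phi \res C'$ is level preserving, which contradicts Proposition
\ref{rewiring:finite}.
\end{proof}

\begin{remark} \label{hom:remark}
Hyperfiniteness pulls back through countable-to-one Borel homomorphisms (see \cite[Proposition
5.2]{DoughertyJacksonKechris}), so the hypothesis on $\phi_*\nu$ is redundant when $\phi$ is
countable-to-one. In the absence of both hypotheses on $\nu$, exhaustion yields a partition of a
$\nu$-conull set into three Borel pieces: one on which $F$ is hyperfinite, one which $\phi$ sends into
a Borel set on which $E$ is hyperfinite, and one on which $\phi(x) \mathrel{E} x$.
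\end{remark}

We next note the resulting strong form of projective separability.

\begin{theorem} \label{hom:unique}
Suppose that $Y$ is a Polish space, $\nu$ is a Borel probability measure on $Y$, $F$ is a
$\nu$-nowhere hyperfinite countable Borel equivalence relation on $Y$, and $\phi$ and $\psi$ are
countable-to-one Borel homomorphisms from $F$ to $E$. Then $\phi(y) \mathrel{E} \psi(y)$ for
$\nu$-almost all $y \in Y$.
\end{theorem}

\begin{proof}
By the Lusin--Novikov theorem, it is enough to consider a $\nu$-positive Borel set on which $\phi$ is
injective. Transfer the restrictions of $F$ and $\nu$ to $X$ through $\phi$, and apply Theorem
\ref{hom:main} and Remark \ref{hom:remark} to $\psi \circ \phi^{-1}$.
\end{proof}

We now turn to Theorem \ref{intro:classification}. For $T$ in the full group of $E$, we write $T(F)$
for $\{(T(x), T(y)) \mid x \mathrel{F} y\}$.

\begin{theorem} \label{hom:conjugacy}
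Suppose that $F$ and $F'$ are $\mu$-nowhere hyperfinite Borel subequivalence relations of $E$ with
respect to which $\mu$ is ergodic. Then $F$ is $\mu$-reducible to $F'$ if and only if there exists $T$
in the full group of $E$ for which $T(F)$ and $F'$ agree on a $\mu$-conull Borel set.
\end{theorem}

\begin{proof}
Any such $T$ is a reduction on a conull set. Conversely, reductions are countable-to-one, so Theorem
\ref{hom:main} ensures that a reduction of $F$ to $F'$ agrees with some $\gamma \in \Gamma$ on a
$\mu$-positive Borel set $B$. By shrinking $B$, we can assume that $\mu(B) = 1/k$ for an integer $k$.
Ergodicity yields Borel injections $f_j \from B \to X$ and $f_j' \from \gamma \cdot B \to X$, for
$j < k$, whose graphs are contained in $F$ and $F'$ respectively, such that the ranges of each family
partition $X$ modulo null sets. The union of the maps $f_j' \circ \gamma \circ f_j^{-1}$ then agrees
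almost everywhere with an element of the full group which is as desired.
\end{proof}

\begin{remark}
Similarly, every isomorphism between restrictions of such a relation $F$ to $\mu$-positive sets
agrees piecewise with elements of $\Gamma$, and therefore preserves $\mu$. So $F$ has trivial
fundamental group, even if its cost is infinite, and its automorphisms all lie in the full group of
$E$. In particular, $E$ has no outer automorphisms.
\end{remark}

The proof of our next result uses the following facts about cost \cite{Gaboriau:Cost}. The cost of a
treeable relation is that of any of its treeings. Restricting to a complete section reduces cost by
the measure of the complement. And an aperiodic treeable relation of cost one on a probability space
is hyperfinite on a conull set.

\begin{theorem} \label{hom:chains}
Suppose that $F \subseteq F'$ are as in Theorem \ref{hom:conjugacy}, $C_\mu(F) < \infty$, and one of the
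two relations is $\mu$-reducible to the other. Then they agree on a $\mu$-conull Borel set.
\end{theorem}

\begin{proof}
We disregard null sets. By Theorem \ref{hom:conjugacy}, there exists $T$ in the full group of $E$ with
$T(F) = F'$. The relations $F_n = T^n(F)$ then increase to a relation $F_\infty$ for which
$T(F_\infty) = F_\infty$.

Suppose first that there exist $m \ge 0$ and $n \ge 1$ for which the set
$B = \{x \mid x \mathrel{F_m} T^n(x)\}$ is $\mu$-positive. For $x, y \in B$, we have
\[
  T^n(x) \mathrel{F_{m+n}} T^n(y) \iff x \mathrel{F_m} y \iff T^n(x) \mathrel{F_m} T^n(y).
\]
So $F_m$ and $F_{m+n}$ agree on $T^n(B)$, and therefore on its $F_m$-saturation, which is conull. Then
$F_m = F_{m+1}$, thus $F = F'$.

It remains to rule out the possibility that there are no such $m$ and $n$. Let $R_n$ be the relation
generated by $F$ and $T^n$, which contains $F_\infty$. If $x \mathrel{R_1} y$, then there is a unique
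$d(x, y) \in \Z$ for which $y \mathrel{F_\infty} T^{d(x,y)}(x)$. Consider the relation on
$X \times \Z/n\Z$ in which $(x, i)$ is related to $(y, i + d(x, y))$ whenever $x \mathrel{R_1} y$. Being
a subequivalence relation of $E$, the relation $R_1$ is treeable \cite[Proposition
3.3]{JacksonKechrisLouveau}, and its treeings lift to treeings of the new relation. The latter
therefore has cost $n C_\mu(R_1)$ with respect to the product of $\mu$ and counting measure. Its
restriction to the complete section $X \times \{0\}$ is a copy of $R_n$, so
\[
  n (C_\mu(R_1) - 1) = C_\mu(R_n) - 1 \le C_\mu(F)
\]
for all $n \ge 1$. Then $C_\mu(R_1) = 1$, so $R_1$ is $\mu$-hyperfinite, contradicting the fact that it
contains $F$.
\end{proof}

\begin{remark}
For each finitely generated non-abelian free group, \cite[Proposition 2.2]{ConleyMiller:Actions}
provides a Borel $\mu$-stratification of $E$ by ergodic free actions of that group. By Theorem
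\ref{hom:chains}, the members of any such stratification are pairwise incomparable under
$\mu$-reducibility.
\end{remark}

\section{Embeddings of factors} \label{factors}

Set $A = L^\infty(X, \mu)$. For a Borel subequivalence relation $F$ of $E$, let $L(F)$ denote the
corresponding von Neumann subalgebra of $L(E) = A \rtimes \Gamma$. It is a factor exactly when $\mu$ is
$F$-ergodic, and amenable exactly when $F$ is $\mu$-hyperfinite \cite{ConnesFeldmanWeiss}. We close by
proving Theorem \ref{intro:factors}.

\begin{theorem}
Suppose that $F$ is a $\mu$-nowhere hyperfinite Borel subequivalence relation of $E$ with respect to
which $\mu$ is ergodic, $t > 0$, and $\theta \from L(F) \to L(E)^t$ is a unital normal
$*$-homomorphism. Then $t$ is an integer. If $F = E$ and $t = 1$, then $\theta$ is surjective.
\end{theorem}

\begin{proof}
Fix an integer $k \ge t$. Equip $\tilde{X} = \{1, \dots, k\} \times X$ with the product $\tilde{\mu}$ of
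counting measure and $\mu$, and with the pullback $\tilde{E}$ of $E$. Set
$\tilde{A} = L^\infty(\tilde{X})$ and $M = L(\tilde{E}) = (M_k(\C) \otimes A) \rtimes \Gamma$. We can view
$\theta$ as a map into $pMp$, where $p$ is a projection of trace $t$. Set $P = \theta(A)$.

We first use a standard argument to conjugate $P$ into $\tilde{A}$. Call a projection
$e \in P' \cap pMp$ \emph{diagonalizable} if there exist a normal $*$-homomorphism
$\pi \from P \to \tilde{A}$ and a partial isometry $v \in M$ such that $vv^* = e$ and $av = v\pi(a)$ for
all $a \in P$. This property passes to subprojections and equivalent projections in $P' \cap pMp$, and
to conjugates under unitaries normalizing $P$. So the supremum $z$ of the diagonalizable projections
commutes with $\theta(L(F))$.

By \cite[Theorem 1.4]{PopaVaes:Cartan}, if $q \in M$ is a projection and $Q \subseteq qMq$ is an abelian
von Neumann subalgebra whose normalizer generates a non-amenable algebra, then a corner of $Q$
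intertwines into $M_k(\C) \otimes A$, and therefore into $\tilde{A}$, in the sense of Popa. If
$z \neq p$, then this applies to $Q = P(p - z)$, and yields a non-zero diagonalizable projection below
$p - z$, which is absurd. So $z = p$, and a maximality argument allows us to write
$p = \sum_j v_j v_j^*$, with $v_j$ and $\pi_j$ as above.

The projection $v_j^* v_j$ lies in the relative commutant of $\pi_j(P)$ in $\pi_j(p) M \pi_j(p)$, in
which $\tilde{A}\pi_j(p)$ is maximal abelian. Every projection in a finite von Neumann algebra is
equivalent to one in any given maximal abelian subalgebra \cite{Kadison}, so we can assume that
$v_j^* v_j \in \tilde{A}$. As $\tilde{\mu}$ is $\tilde{E}$-ergodic and $t \le k$, we can also assume that
these projections are pairwise orthogonal. After conjugating by $\sum_j v_j$, we therefore have
$p = 1_Y$ and $P \subseteq L^\infty(Y)$ for a Borel set $Y \subseteq \tilde{X}$.

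There is now a Borel function $\phi \from Y \to X$ such that $\theta(a) = a \circ \phi$ for all $a \in A$,
and the uniqueness of the trace on $L(F)$ ensures that $\phi_*(\tilde{\mu} \res Y) = t\mu$. Set
\[
  R = \{(y, y') \in \tilde{E} \res Y \mid \phi(y) \mathrel{F} \phi(y')\}.
\]
If $u_T$ is the unitary associated with an element $T$ of the full group of $F$, then
$\theta(u_T)(a \circ \phi) = (a \circ T^{-1} \circ \phi)\theta(u_T)$ for all $a \in A$. So the kernel of
$\theta(u_T)$ is supported on pairs $(y, y')$ with $\phi(y) = T(\phi(y'))$, and it follows that
$\theta(L(F)) \subseteq L(R)$. If $R$ were hyperfinite on a $\tilde{\mu}$-positive Borel set, then cutting
down by its $R$-saturation would embed $L(F)$ into an amenable finite von Neumann algebra. Hence $R$ is
$\tilde{\mu}$-nowhere hyperfinite.

By applying Theorem \ref{hom:main} on each of the sets $Y \cap (\{i\} \times X)$, we see that
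$\phi(i, x) \mathrel{E} x$ almost everywhere. Then $\phi$ is given piecewise by elements of $\Gamma$, so
the density of $\phi_*(\tilde{\mu} \res Y)$ at almost every $x$ is $|\phi^{-1}(x)|$. Thus $t$ is an integer.

If $t = 1$, then $\phi$ is a bijection modulo null sets, and after a further conjugation, $\theta$ is a
map into $L(E)$ which is the identity on $A$. If $F = E$ as well, then $\theta(u_\gamma) u_\gamma^*$
commutes with $A$, and is therefore in $A$, for all $\gamma \in \Gamma$. So $\theta$ is surjective.
\end{proof}

\end{document}
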